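# A short proof of quantum diffusion in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a short proof of the theorem of Erdős, Salmhofer and Yau on the weakly coupled random Schrödinger equation. At time $\lambda^{-2-\kappa}T$ and on the length scale $\lambda^{-2-\kappa/2}$, the averaged Wigner distribution converges to a solution of a heat equation. One argument covers the Anderson model on $\mathbb Z^3$ and the Poisson model on $\mathbb R^3$. It works for $0<\kappa<1/50$ and needs five moments of the disorder. No graphs are used. Resampling one cell of the potential gives a closed equation for a $2\times2$ block resolvent, and positivity converts its solution into a statement at a fixed time.

## 1 Introduction

Einstein explained diffusion as the accumulated effect of many collisions, each obeying reversible mechanics. To make this a theorem, one must show that the collisions decorrelate in a scaling limit. For classical particles this was achieved in several models by Kesten and Papanicolaou [KP], Bunimovich and Sinai [BS], and Dürr, Goldstein and Lebowitz [DGL].

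The quantum counterpart is the equation
$$i\partial_t\psi_t=H\psi_t,\qquad H=e(p)+\lambda V,\tag{1.1}$$
with a dispersion law $e$, a random potential $V$ and a small coupling $\lambda$. For $t\sim\lambda^{-2}$ it leads to a linear Boltzmann equation, as shown by Spohn [S], Erdős and Yau [EY], and Chen [C]. Diffusion needs longer times, over which the number of collisions diverges.

Erdős, Salmhofer and Yau announced the diffusive limit in [ESY1], for $\kappa<1/2000$ on the lattice and $\kappa<1/500$ in the continuum. Their complete proofs [ESY2, ESY3] classify and estimate Feynman graphs of unbounded order. Hernández [H1] gave another graphical derivation in the continuum.

The closest work to ours is that of Black, Drogin and Hernández [BDH1, BDH2], simplified in [H2] and extended to block models in [F]. It avoids graphs and reaches $\kappa<2/9$ on $\mathbb Z^3$, with high probability. It treats Gaussian lattice potentials and position observables, and its dynamical conclusions are time-averaged bounds. It does not give the limit theorem of [ESY1].

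We take our plan from [BDH2]. Matrix concentration controls the resolvent just above the kinetic scale. This control survives somewhat below that scale, makes the resolvent concentrate, and closes a self-consistent equation. The plan is shortened and completed here in three ways.

1. One application of the matrix Bernstein inequality gives the a priori bound. Neither a Dyson series nor a restriction theorem for the energy surface is needed.
2. One resampling identity, applied to a triangular block operator, gives both the self-energy and the ladder equation for a general distribution. Only a variance has to be estimated. There is no cumulant expansion, no high-probability local law and no stability analysis.
3. The two-energy correlation measure is positive and has known mass. Pointwise limits of resolvents therefore determine the evolution at a fixed time, with no uniformity in the energy.

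Several other ingredients are borrowed. The smallness of the potential between square roots of the free resolvent is noted in [BDH2], where it is traced to [B, SSW, BDH1]. The ladder equation is a version of the $T$-equation of [EKYY]. Resampling in place of integration by parts comes from Stein's method. Block linearization, the trace per unit volume and the correlation measure are standard tools; for the last two see [BES].

## 2 Statement of main result

We use the Fourier transform with kernel $e^{-2\pi ip\cdot x}$ and identify multipliers with their symbols. The potential is
$$V(x)=\sum_j v_jB(x-y_j),\qquad \mathbb Ev_j=0,\quad \mathbb Ev_j^2=1,\quad \mathbb E|v_j|^5<\infty ,$$
where the $v_j$ are real, i.i.d. and independent of the $y_j$. There are two models.

* **Lattice.** The $y_j$ enumerate $\mathbb Z^3$, $B=\delta_0$, and $e(p)=\sum_i(1-\cos2\pi p_i)$ on $\mathbb T^3$.
* **Continuum.** The $y_j$ form a Poisson process of unit density in $\mathbb R^3$, and $e(p)=p^2/2$. The function $B$ is real, radial and Schwartz, with $0\in\operatorname{supp}\hat B$.

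In the continuum, Borel–Cantelli gives $|V(x)|\le C_\omega\langle x\rangle$ almost surely. Hence $H$ is essentially self-adjoint on $C_c^\infty$ [RS, Theorem X.38]. Its domain is thus the maximal one, which justifies the resolvent identities below.

Call an energy $E$ *regular* if $E\in(0,6)\setminus\{2,4\}$ on the lattice, or $E>0$ in the continuum. For such $E$ set
$$[u](E)=\int u(p)\,\delta(e(p)-E)\,dp,\qquad \Phi=[1],\qquad \langle u\rangle_E=[u](E)/\Phi(E).$$
Let $k=|\hat B|^2$, so that $k=1$ on the lattice. The collision operator on the shell $\Sigma_E=\{e=E\}$ is
$$L=K-\gamma,\qquad KF(p)=2\pi[k(p-\cdot)F](E),\qquad \gamma=K1 .$$

By symmetry $\gamma$ is constant on the shell, and it is positive. The operator $K$ is compact and self-adjoint for $\langle\cdot\rangle_E$, and $L\le0$. If $LF=0$, then $F$ is continuous, and the vanishing of the Dirichlet form gives $F(p)=F(q)$ whenever $k(p-q)>0$. Such steps connect the shell; in the continuum this uses $0\in\operatorname{supp}\hat B$. So $\ker L$ consists of the constants and $L$ has a spectral gap.

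Since $\langle\nabla e\rangle_E=0$, we may define
$$D_{ij}(E)=(2\pi)^{-2}\big\langle\partial_ie\,(-L)^{-1}\partial_je\big\rangle_E .$$

The Wigner distribution has the spatial Fourier transform $\hat W_\psi(w,v)=\overline{\hat\psi(v-w/2)}\,\hat\psi(v+w/2)$. Its rescaling is $W^\varepsilon_\psi(X,v)=\varepsilon^{-3}W_\psi(X/\varepsilon,v)$, where $X\in(\varepsilon\mathbb Z/2)^3$ on the lattice. For an observable $\tilde{\mathcal O}(X,v)=\int\mathcal O(\xi,v)e^{2\pi i\xi\cdot X}d\xi$, we write the pairing in its Plancherel form,
$$\langle\mathcal O,\mathbb EW^\varepsilon_\psi\rangle=\iint\mathcal O(\xi,v)\,\mathbb E\hat W_\psi(-\varepsilon\xi,v)\,dv\,d\xi .$$
Call $(\psi_0,\mathcal O)$ *admissible* if $\psi_0\in L^2$, if $\mathcal O(\xi,\cdot)\in L^1\cap L^\infty$ for almost every $\xi$, and if one of the following holds:

(a) $\int\|\mathcal O(\xi,\cdot)\|_\infty\,d\xi<\infty$;

(b) $\mathcal O\in L^1$ and $\hat\psi_0$ is bounded.

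**Theorem 1 (Diffusion on $\mathbb Z^3$).** *Let $0<\kappa<1/50$, $T>0$, $t=\lambda^{-2-\kappa}T$ and $\varepsilon=\lambda^{2+\kappa/2}$. For admissible $(\psi_0,\mathcal O)$,*
$$\lim_{\lambda\to0}\langle\mathcal O,\mathbb EW^\varepsilon_{\psi_t}\rangle=\iint\tilde{\mathcal O}(X,v)\,f(T,X,e(v))\,dX\,dv,\tag{2.1}$$
*where*
$$\partial_Tf=\nabla_X\cdot D(E)\nabla_Xf,\qquad f(0,X,E)=\delta(X)\,\langle|\hat\psi_0|^2\rangle_E .$$
*Here $D_{ij}(E)=\langle\sin2\pi p_i\,\sin2\pi p_j\rangle_E/(2\pi\Phi(E))$.*

**Theorem 2 (Diffusion on $\mathbb R^3$).** *The same limit holds in the continuum. There $D(E)$ is the scalar*
$$\frac1{3(2\pi)^2}\int_0^\infty\langle p(s)\cdot p(0)\rangle_E\,ds,$$
*where $p(s)$ is the stationary jump process generated by $L$.*

The explicit forms of $D$ follow from $-L=2\pi\Phi$ on functions of mean zero in the first case, and from isotropy in the second.

*Remarks.* (i) The lattice hypotheses of [ESY1] imply (b). We do not need the assumption $\mathbb Ev_j^3=0$ made there. The initial datum is printed in [ESY1] with $[\,\cdot\,]$ in place of $\langle\cdot\rangle_E$. Conservation of mass requires the normalized average, and the final computation of that paper produces it.

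(ii) Case (a) covers all Schwartz observables, the class used in [ESY3], and all $L^2$ data. The continuum statement in [ESY1] asks only that $\mathcal O\in C^1$ and $\iint|\xi||\mathcal O|<\infty$. Splitting at $|\xi|=1$ shows that we cover this class when $\mathcal O$ and $\hat\psi_0$ are bounded. Some additional condition is needed for the limit to be finite. For example, the right side of (2.1) is infinite if $\hat B(0)\ne0$, $\mathcal O=e^{-\langle\xi\rangle^4v^2}$ and $|\hat\psi_0|^2=|v|^{-2}$ near $0$.

Besides textbook analysis, we use three results.

* **Efron–Stein inequality.** Let $F$ be a square-integrable, Hilbert-space-valued function of independent variables. Let $F^y$ be obtained by resampling the $y$-th variable. Then $\mathbb E\|F-\mathbb EF\|^2\le\frac12\sum_y\mathbb E\|F-F^y\|^2$.

* **Matrix Bernstein inequality** ([T, Theorem 7.3.1], after [M]). Let $Z_j$ be finitely many independent centred Hilbert–Schmidt operators with $\|Z_j\|\le\Lambda$. Suppose that $\|\sum\mathbb EZ_jZ_j^*\|$ and $\|\sum\mathbb EZ_j^*Z_j\|$ are at most $\sigma^2$. Then, for $u\ge\sigma+\Lambda/3$,
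$$\mathbb P\Big(\big\|\sum Z_j\big\|>u\Big)\le8\Big(1+\sigma^{-2}\sum\mathbb E\|Z_j\|_{HS}^2\Big)\exp\Big(\frac{-u^2/2}{\sigma^2+\Lambda u/3}\Big).$$
The cited statement is for matrices, with the intrinsic dimension as prefactor. Adjoining one eigenvalue $\sigma^2$ to its variance bounds gives this form, and finite-rank compression extends it to operators.

* **Bessel bounds** [K, Section 3]. For $s>0$ and $n\ge1$, one has $|J_n(s)|\le|s^2-n^2+\frac14|^{-1/4}$ and $|J_0(s)|\le\min(1,s^{-1/2})$.

## 3 The averaged resolvent

Throughout, $\lambda$ is small and
$$\eta=\lambda^{2+\kappa},\qquad \alpha=\lambda^{\kappa/2},\qquad N=\lambda^{-\kappa}=\lambda^2/\eta,\qquad \ell=\log(1/\lambda).$$
The symbols $\lesssim$ and $O(\cdot)$ allow a factor $C\ell^C$. Constants may depend on the model and on the fixed data $\xi,a,E$ introduced below. No uniformity in these data is needed.

### 3.1 Reduction to a correlation function

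Divide space into unit cells indexed by $x\in\mathbb Z^3$, with indicators $1_x$. On the lattice a cell is a site. A random operator is *covariant* if translating the potential translates the operator. Its expectation is then a multiplier.

Covariant kernels with
$$\|A\|_\tau^2:=\mathbb E\|A1_0\|_{HS}^2=\mathbb E\|1_0A\|_{HS}^2<\infty$$
form a Hilbert space. The two expressions agree by translation invariance. They show that left and right multiplication by bounded covariant operators are bounded, commute with each other, and respect adjoints. For a multiplier $a$ we have $\|a\|_\tau=\|a\|_2$ and $(a,A)_\tau=\int\bar a\,\mathbb EA\,dp$.

Fix $\xi$ and let $\zeta=\varepsilon\xi=\lambda^2\alpha\xi$. With $\mathsf x$ the position operator, put
$$e_\pm(p)=e(p\pm\zeta/2),\qquad H_\pm=e_\pm+\lambda V=e^{\mp i\pi\zeta\cdot\mathsf x}He^{\pm i\pi\zeta\cdot\mathsf x},$$
and define the multiplier $\mathcal Ta=\mathbb E\,[e^{itH_+}a\,e^{-itH_-}]$. By the definition of $\hat W$,
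$$\int a(v)\,\mathbb E\hat W_{\psi_t}(-\zeta,v)\,dv=\int\rho_\zeta\,\mathcal Ta\,dp,\qquad\rho_\zeta=\hat W_{\psi_0}(-\zeta,\cdot).$$

**Proposition 3.** *Let $d(E)=4\pi^2\,\xi\cdot D(E)\xi$. For every complex $a\in C_c^\infty$,*
$$\lim_{\lambda\to0}\int\bar a\,\mathcal Ta\,dp=\int\Phi(E)\,|\langle a\rangle_E|^2e^{-Td(E)}\,dE .$$

*Proof of Theorems 1 and 2.* By polarization,
$$\int\rho\,\mathcal Ta\,dp\longrightarrow\int\Phi\,\langle\rho\rangle_E\langle a\rangle_E\,e^{-Td}\,dE\qquad(\rho,a\in C_c^\infty).$$
Both sides are bounded by $\|\rho\|_1\|a\|_\infty$ and by $\|\rho\|_\infty\|a\|_1$. For the left side, use $\|\mathcal Ta\|_\infty\le\|a\|_\infty$ and $\int\rho\,\mathcal Ta=\int a\,\mathbb E[e^{-itH_-}\rho\,e^{itH_+}]$.

Now $\rho_\zeta\to|\hat\psi_0|^2$ in $L^1$. Approximate first $|\hat\psi_0|^2$ and then $a=\mathcal O(\xi,\cdot)$ in $L^1$ by functions in $C_c^\infty$. This gives
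$$\int\rho_\zeta\,\mathcal Ta\,dp\longrightarrow\int\mathcal O(\xi,v)\,\langle|\hat\psi_0|^2\rangle_{e(v)}\,e^{-Td(e(v))}\,dv$$
for almost every $\xi$. Under (a) or (b), the same two bounds allow dominated convergence in $\xi$. The result is (2.1). ∎

### 3.2 The resampling identity

Fix $a\in C_c^\infty$ and a regular energy $E$. Let
$$z=E+i\eta,\qquad z'=E+\lambda^2\theta\pm i\eta,$$
with $\theta$ in a bounded set. Write $G_\pm(z)=(H_\pm-z)^{-1}$. The quantity to be computed is
$$Q(z',z)=\big(a,\;G_+(z')\,a\,G_-(z)\big)_\tau .$$
The product of resolvents in $Q$ is a corner of a single resolvent:
$$\mathbf h=\begin{pmatrix}e_+-z'&-\eta a\\0&e_--z\end{pmatrix},\qquad 
\mathbf G=(\mathbf h+\lambda V)^{-1}=\begin{pmatrix}G_+(z')&\eta\,G_+(z')aG_-(z)\\0&G_-(z)\end{pmatrix}.$$
In particular $\|\mathbf G\|\le C/\eta$.

In Sections 3.2 and 3.3 we assume that
$$|v_j|\le C\lambda^{-9/10}.\tag{3.1}$$
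The law of $v_j$ may then depend on $\lambda$, with mean $0$, variance $1$ and bounded fifth moment. Section 3.4 removes this assumption.

Let $\chi_x$ be multiplication by $\delta_x$ on the lattice, and by $\langle\,\cdot-x\rangle^{-4}$ in the continuum. On the lattice, $\|\chi_xA\chi_y\|_{HS}$ is just the size of the entry $A_{xy}$.

Let $W_x$ be the potential of the $n_x$ obstacles in cell $x$. The $W_x$ are independent and centred, and their laws are translates of each other. We can write $W_x=\chi_xw_x\chi_x$, where $\|w_x\|$ is at most $C$ times the sum of the $|v_j|$ in the cell. Hence $\mathbb E\|w_x\|^5\le C$.

Since $\sum_x\|1_0\chi_x\|<\infty$, operators $Y_x$ whose laws are translates of each other satisfy
$$\Big(\mathbb E\Big\|1_0\sum_x\chi_xY_x\Big\|^2_{HS}\Big)^{1/2}\le C\big(\mathbb E\|Y_0\|_{HS}^2\big)^{1/2}.\tag{3.2}$$

We measure a column and a row of $\mathbf G$ by
$$X_q=\Big(\sum_y\|\chi_y\mathbf G\chi_0\|_{HS}^q\Big)^{1/q}+\Big(\sum_y\|\chi_0\mathbf G\chi_y\|_{HS}^q\Big)^{1/q}.$$
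Note that $X_2$ is comparable to $\|\mathbf G\chi_0\|_{HS}+\|\chi_0\mathbf G\|_{HS}$. The following estimate is the main technical input, and it is proved in Section 3.3.

**Theorem 4 (A priori bound).** *In $L^m(\mathbb P)$, for every $m<\infty$,*
$$X_{14}\lesssim N,\qquad X_2\lesssim N/\lambda .$$

Interpolation gives $X_4\le X_2^{5/12}X_{14}^{7/12}\lesssim N\lambda^{-5/12}$ in the same sense. What matters is that $5/12<1/2$.

**Proposition 5 (Closed equation).** *The symbol $\mathbf g=\mathbb E\mathbf G$ satisfies*
$$(\mathbf h-\lambda^2\,k*\mathbf g)\,\mathbf g=1+\mathbf r,\qquad\|\mathbf r\|_2\lesssim\lambda^{7/6}N^3.\tag{3.3}$$
*Moreover, $\|\mathbf g\|_2\lesssim N/\lambda$ and $\|k*\mathbf g\|_{C^1}\lesssim N$.*

*Proof.* Let $\mathbf G^y$ be the resolvent obtained when $W_y$ is replaced by an independent copy $\tilde W_y=\chi_y\tilde w_y\chi_y$. It has the law of $\mathbf G$, it is independent of $W_y$, and
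$$\mathbf G-\mathbf G^y=-\lambda\,\mathbf G\,(W_y-\tilde W_y)\,\mathbf G^y.\tag{3.4}$$
Write $\tilde X_q$ for the quantity $X_q$ formed with $\mathbf G^0$.

Apply the Efron–Stein inequality, and translate its $y$-th term by $-y$. Then Cauchy–Schwarz and Hölder give
$$\begin{aligned}
\mathbb E\|\chi_0(\mathbf G-\mathbf g)\chi_0\|_{HS}^2
&\le\lambda^2\,\mathbb E\,\|w_0-\tilde w_0\|^2\sum_y\|\chi_y\mathbf G\chi_0\|_{HS}^2\|\chi_0\mathbf G^0\chi_y\|_{HS}^2\\
&\le\lambda^2\,\mathbb E\,\|w_0-\tilde w_0\|^2X_4^2\tilde X_4^2\ \lesssim\ \lambda^{1/3}N^4 .
\end{aligned}\tag{3.5}$$

Next, $\mathbb E\,W_y\mathbf G^y=0$. Hence (3.4) gives
$$\mathbb E\,W_y\mathbf G=-\lambda\,\mathbb E\,W_y\,\mathbf g\,(W_y-\tilde W_y)\mathbf G^y-\lambda\chi_yY_y,$$
where
$$Y_y=\mathbb E\,w_y\chi_y(\mathbf G-\mathbf g)(W_y-\tilde W_y)\mathbf G^y .$$
Since $W_y$ is centred and independent of $(\tilde W_y,\mathbf G^y)$, the first expectation on the right equals $\mathbb E[W_y\mathbf gW_y]\,\mathbf g$ exactly. Also $\sum_y\mathbb E[W_y\mathbf gW_y]=k*\mathbf g$.

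Inserting this in $\mathbf h\mathbf g+\lambda\,\mathbb EV\mathbf G=1$ gives the equation in (3.3), with $\mathbf r=\lambda^2\sum_y\chi_yY_y$. Hölder's inequality with exponents $5,2,5,10$ and (3.5) give
$$\|Y_0\|_{HS}\le C\,\mathbb E\big[\|w_0\|\,\|\chi_0(\mathbf G-\mathbf g)\chi_0\|_{HS}\,\|w_0-\tilde w_0\|\,\tilde X_2\big]\lesssim\lambda^{1/6}N^2\cdot N/\lambda .$$
The bound on $\mathbf r$ follows from (3.2).

Finally, $\|\mathbf g\|_2\le C\,\mathbb EX_2$. If $\check{\mathbf g}$ is the convolution kernel of $\mathbf g$, then $k*\mathbf g$ is the Fourier transform of $(B*B)\check{\mathbf g}$. Since $B*B$ decays rapidly, Cauchy–Schwarz gives
$$\|k*\mathbf g\|_{C^1}\le C\|\chi_0\mathbf g\chi_0\|_{HS}\le C\,\mathbb EX_{14}\lesssim N.\qquad∎$$

### 3.3 Proof of the a priori bound

**Step 1: the free resolvent.** There is a function $\varpi\in\ell^7(\mathbb Z^3)$ such that
$$\|\chi_x(e(p)-w)^{-1}\chi_y\|\le\varpi(x-y)\qquad(\operatorname{Im}w>0).\tag{3.6}$$
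In the continuum, the explicit kernel is bounded by $C$ divided by the distance. So $\varpi(x)=C\langle x\rangle^{-1}$ works.

On the lattice, the kernel of $e^{-ise(p)}$ has modulus $\prod_i|J_{x_i}(s)|$. The Bessel bounds and scaling give $\int_0^\infty|J_n|^3ds\le C\langle n\rangle^{-1/2}$. By Hölder's inequality in $s$, the function $\varpi(x)=C\prod_i\langle x_i\rangle^{-1/6}$ works.

Put $\eta_0=\lambda^2\ell^5$, and factor $(e-E-i\eta_0)^{-1}=S\tilde S$, where $S>0$ is given by
$$S^2=1+\int_{\eta_0}^1\operatorname{Im}\frac1{e-E-is}\,\frac{ds}s\ \asymp\ 1+\frac1{|e-E|+\eta_0}.$$
Directly from this formula and (3.6),
$$|\tilde S|\le CS\le C\eta_0^{-1/2},\qquad\|\tilde S\chi_x\|_{HS}^2\le C\ell,\qquad\|\chi_xS^2\chi_y\|\le C\ell\,\varpi(x-y).\tag{3.7}$$
By Young's inequality, the operator matrix $(\chi_xS^2\chi_y)_{x,y}$ maps $\ell^{14/13}$ to $\ell^{14}$ with norm at most $C\ell$. The $TT^*$ argument, in the Hilbert space of Hilbert–Schmidt operators, yields
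$$\Big(\sum_y\|\chi_ySA\|_{HS}^{14}\Big)^{1/14}\lesssim\|A\|_{HS}.\tag{3.8}$$

**Step 2: the potential is a small perturbation at height $\eta_0$.** Let $R=\lambda^{-7}$ and $V_R=\sum_{|x|\le R}W_x$. Condition on the positions of the obstacles, and suppose that
$$n_x\le\ell^2(1+|x|/R)\quad\text{for all }x.\tag{3.9}$$
This is automatic on the lattice. In the continuum it fails with probability at most $CR^3e^{-\ell^2}$.

Write $Z=\lambda\tilde SV_RS=\sum_jv_jA_j$, where $A_j=\lambda\tilde SB_jS$ and $B_j=B(\cdot-y_j)$. For $y_j$ in cell $x$, (3.7) gives
$$\|A_j\|_{HS}\le C\lambda\ell,\qquad B_jS^2B_j+B_j|\tilde S|^2B_j\le C\ell\chi_x^2 .$$
Together with (3.1) and (3.9), this shows
$$\|v_jA_j\|\le C\lambda^{1/10}\ell,\qquad\Big\|\sum A_jA_j^*\Big\|+\Big\|\sum A_j^*A_j\Big\|\le\frac{C\lambda^2\ell^3}{\eta_0}=\frac C{\ell^2}.$$
By Bernstein's inequality, $\|Z\|\le\frac12$ outside an event of probability $\lambda^{-C}e^{-c\ell^2}$.

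Call the event that (3.9) holds and $\|Z\|\le\frac12$ *good*. Its complement has probability smaller than every power of $\lambda$. On the good event,
$$G_*:=(e+\lambda V_R-E-i\eta_0)^{-1}=S(1+Z)^{-1}\tilde S.\tag{3.10}$$

**Step 3: from $\eta_0$ down to $\eta$.** Conjugate by $\operatorname{diag}(e^{i\pi\zeta\cdot\mathsf x},e^{-i\pi\zeta\cdot\mathsf x})$. This changes neither $V$ nor $X_q$, and it puts $\mathbf h$ in the form
$$\mathbf h=e(p)-E-i\eta_0-\mathbf A,\qquad\|\mathbf A\|\le C\eta_0,\qquad\|[\mathsf x_i,\mathbf A]\|\le C .$$
The adjoint of $\mathbf h$ has the same form, so it suffices to estimate columns.

Let $\mathbf G_R=(\mathbf h+\lambda V_R)^{-1}$, which has norm at most $C/\eta$. On the good event, two resolvent identities, (3.7) and (3.10) give
$$\mathbf G_R=G_*+G_*\mathbf AG_*+G_*\mathbf A\mathbf G_R\mathbf AG_*=S\,\mathbf Y\tilde S,\qquad\|\mathbf Y\|\le C\eta_0/\eta\lesssim N .$$
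Hence $\|\mathbf G_R\chi_0\|_{HS}\lesssim N/\lambda$ by (3.7). Applying (3.8) with $A=\mathbf Y\tilde S\chi_0$ shows that the $\ell^{14}$ norm of this column is $\lesssim N$.

**Step 4: infinite volume.** On the good event, $\lambda|V_R|\le1$ and $\lambda|V-V_R|\le\langle\mathsf x\rangle/R$. The first bound implies $\|\mathbf G_R(1+e)\|\le C/\eta$.

The operators $(1+e)^{-1}\chi_0$ and $(1+e)^{-1}\mathsf x_i\chi_0$ are Hilbert–Schmidt, and $|\nabla e|\le C(1+e)$. So the identity
$$\mathsf x_i\mathbf G_R\chi_0=\mathbf G_R\mathsf x_i\chi_0-\mathbf G_R[\mathsf x_i,\mathbf h]\mathbf G_R\chi_0$$
gives $\|\langle\mathsf x\rangle\mathbf G_R\chi_0\|_{HS}\le C\eta^{-2}$. Therefore
$$\|(\mathbf G-\mathbf G_R)\chi_0\|_{HS}=\|\mathbf G\,\lambda(V-V_R)\mathbf G_R\chi_0\|_{HS}\le C\eta^{-3}/R\le1 .$$
This proves both bounds of the theorem on the good event.

On its complement a crude bound suffices. We always have $\lambda|V|\le C\Xi\langle\mathsf x\rangle$, where $\Xi=1+\sup_xn_x/\langle x\rangle$ has finite moments of all orders. With $F=(1+e)^{-1}\chi_0$, the operator $\langle\mathsf x\rangle F$ is Hilbert–Schmidt, and
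$$\mathbf G\chi_0=F+\mathbf G\,(1+E+i\eta_0+\mathbf A-\lambda V)F .$$
Thus $X_{14}\le X_2\le C\Xi/\eta$. The complement of the good event therefore contributes negligibly to every moment. ∎

### 3.4 Removal of the truncation

For the original variables $v_j$, let $v_j^\circ$ be $v_j1_{\{|v_j|\le\lambda^{-9/10}\}}$, centred and normalized to variance one. These variables satisfy (3.1). The fifth moment bound gives $\|v_j-v_j^\circ\|_{L^{9/4}(\mathbb P)}\le C\lambda^{11/10}$. We mark all quantities of the truncated model by $^\circ$.

**Lemma 6.** $\lambda^2|Q-Q^\circ|\lesssim\lambda^{1/10}N^3\to0$.

*Proof.* Let $G$ be either $G_+(z')$ or $G_-(z)$. Use the resolvent identity, (3.2), Theorem 4 and Hölder's inequality with exponents $9/4$ and $18$:
$$\|G-G^\circ\|_\tau\le\frac\lambda\eta\|(V-V^\circ)G^\circ\|_\tau\le\frac{C\lambda}\eta\big\|\,\|w_0-w_0^\circ\|\,X_2^\circ\big\|_{L^2(\mathbb P)}\lesssim\lambda^{-9/10}N^2 .$$
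In particular, both $\|G^\circ\|_\tau$ and $\|G\|_\tau$ are $\lesssim N/\lambda$. The expression $Q=(G_+^*a,aG_-)_\tau$ is bilinear in $G_+$ and $G_-$, and is bounded by $\|a\|_\infty^2\|G_+\|_\tau\|G_-\|_\tau$. The claim follows. ∎

## 4 Computation of the main term and the heat equation

### 4.1 The Boltzmann resolvent

Put $\varphi=\xi\cdot\nabla e$ and $s=2\alpha^2+i\theta$.

**Proposition 7.** *Let $E$ be regular. Uniformly for bounded $\theta$,*
$$\begin{aligned}
\lambda^2Q(E+\lambda^2\theta-i\eta,\,E+i\eta)&=2\pi\Phi(E)\,\big\langle\bar a\,(s-i\alpha\varphi-L)^{-1}a\big\rangle_E+o(1),\\
\lambda^2Q(E+\lambda^2\theta+i\eta,\,E+i\eta)&=o(1).
\end{aligned}$$

*Proof.* By Lemma 6 we may assume (3.1). Write
$$\mathbf g=\begin{pmatrix}g'&\eta b\\0&g\end{pmatrix},\qquad\beta=\lambda^2\,k*b .$$
Then $Q=\int\bar ab$, and Proposition 5 gives $\|\beta\|_{C^1}\lesssim N^2$.

**Step 1: the self-energy.** Let $\omega=|e-E|/(1+|e-E|)$. Equation (3.3) has the form $(e-E)\mathbf g=1+\mathbf r+\mathbf c\,\mathbf g$, with $|\mathbf c|\lesssim\lambda^2N(1+|e-E|)$. Dividing by $1+|e-E|$ shows that $\|\omega\mathbf g\|_2\lesssim1$.

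The function $(k*g)(\cdot+\zeta/2)$ equals $k*\mathbb E(H-z)^{-1}$. It is constant on the lattice and radial in the continuum. Let $\sigma$ be its value on $\Sigma_E$. Then
$$\operatorname{Im}\sigma\ge0,\qquad|\sigma|\lesssim N,\qquad|k*g-\sigma|\lesssim N(\omega+\lambda^2).$$
Replacing $k*g$ by $\sigma$ in (3.3) thus changes $\mathbf r$ by only $O(\lambda^2N)$ in $L^2$. So
$$g=\frac{1+r}{e_--z-\lambda^2\sigma},\qquad\|r\|_2\lesssim\lambda^{7/6}N^3 .$$

Choose $p_0\in\Sigma_E$ and set $\Theta(w)=\int k(p_0-q)(e(q)-w)^{-1}dq$. Convolve the last formula with $k$ and evaluate at $p_0+\zeta/2$. Since $\|(e-z-\lambda^2\sigma)^{-1}\|_2\le C\eta^{-1/2}$, we get
$$\sigma=\Theta(z+\lambda^2\sigma)+O(\lambda^{1/6}N^4).$$
The function $\Theta$ is the Cauchy transform of the integrable density $[k(p_0-\cdot)]$, which is smooth near $E$. So $\Theta$ is $\frac12$-Hölder up to the real axis there. Consequently
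$$\sigma=\Theta_0+O(\lambda^{1/6}N^4),\qquad\Theta_0=\Theta(E+i0),\qquad\operatorname{Im}\Theta_0=\gamma/2 .$$

The same argument applies to $g'$. Its limiting value is $\Theta_0'=\Theta_0$ if $\operatorname{Im}z'>0$, and $\Theta_0'=\overline{\Theta_0}$ otherwise. Define
$$M=(e_--z-\lambda^2\Theta_0)^{-1},\qquad M'=(e_+-z'-\lambda^2\Theta_0')^{-1}.$$
Replace the diagonal entries of $k*\mathbf g$ in (3.3) by $\Theta_0'$ and $\Theta_0$. As $\|\mathbf g\|_2\lesssim N/\lambda$, the second column becomes
$$g=M(1+r_1),\qquad b=M'\big((a+\beta)g+r_2/\eta\big),\qquad\|r_1\|_2+\|r_2\|_2\lesssim\lambda^{7/6}N^5 .$$
Both $|M|$ and $|M'|$ are at most $C/(|e-E|+\lambda^2)$. Hence $\|M'\|_2\le C\lambda^{-1}$ and $\|M'M\|_2\le C\lambda^{-3}$. For bounded $u$ it follows that
$$\lambda^2\int ub=\lambda^2\int u\,(a+\beta)M'M+O(\lambda^{1/6}N^7)\|u\|_\infty.\tag{4.1}$$

**Step 2: one rung of the ladder.** We claim that for $u\in C^1$,
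$$\lambda^2\int uM'M=O(\lambda^2)\|u\|_{C^1}+\begin{cases}2\pi\big[u/(\gamma+s-i\alpha\varphi)\big](E),&\operatorname{Im}z'<0,\\[2pt]0,&\operatorname{Im}z'>0.\end{cases}\tag{4.2}$$
The region outside a fixed neighbourhood of $\Sigma_E$ contributes only to the error. Inside it, use coordinates $q\in\Sigma_E$ and $y=e(p)-E$, given by the flow of $\nabla e/|\nabla e|^2$. In these coordinates,
$$e_\pm(p)=E+y\pm\tfrac12\lambda^2\alpha\varphi(q)+O(\lambda^2|y|+\lambda^4).$$
Drop the last term, and replace $u$ and the Jacobian by their values at $y=0$. The resulting error is at most $C\|u\|_{C^1}\lambda^2\int_{|y|\le1}(|y|+\lambda^2)^{-1}dy$.

Extend the $y$-integral to $\mathbb R$, at a further cost $O(\lambda^2)\|u\|_\infty$. It becomes $\lambda^2\int(y-y_0)^{-1}(y-y_0')^{-1}dy$, with
$$y_0=z-E+\lambda^2\big(\Theta_0+\tfrac12\alpha\varphi(q)\big),\qquad y_0'=z'-E+\lambda^2\big(\Theta_0'-\tfrac12\alpha\varphi(q)\big).$$
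If $\operatorname{Im}z'>0$, both poles lie in the upper half-plane and the integral vanishes. Otherwise it equals
$$\frac{2\pi i\lambda^2}{y_0-y_0'}=\frac{2\pi}{\gamma+s-i\alpha\varphi(q)}.$$
This proves (4.2).

**Step 3: the equation on the shell.** If $\operatorname{Im}z'>0$, then (4.1) with $u=\bar a$ and (4.2) finish the proof. Otherwise define $F=(a+\beta)/(\gamma+s-i\alpha\varphi)$ on $\Sigma_E$. Taking $u=k(p-\cdot)$ and $u=\bar a$ in (4.1), and using (4.2), we obtain
$$\beta=KF+O(\lambda^{1/6}N^7)\ \text{ on }\Sigma_E,\qquad\lambda^2Q=2\pi\Phi\,\langle\bar aF\rangle_E+O(\lambda^{1/6}N^7).$$
The first relation says that
$$(s-i\alpha\varphi-L)F=a+O(\lambda^{1/6}N^7).$$
The operator on the left has real part at least $2\alpha^2$, so its inverse has norm at most $N/2$. The total error is therefore $O(\lambda^{1/6}N^8)$. It tends to zero because $8/50<1/6$. ∎

### 4.2 Two frequency scales

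Let $\mathcal R(s)=\langle\bar a\,(s-i\alpha\varphi-L)^{-1}a\rangle_E$.

**Lemma 8.** *As $\alpha\to0$, for fixed real $\vartheta$ and fixed real $\theta\neq0$,*
$$\alpha^2\mathcal R\big(\alpha^2(2+i\vartheta)\big)\to\frac{|\langle a\rangle_E|^2}{2+i\vartheta+d(E)},\qquad\mathcal R(2\alpha^2+i\theta)\to\big\langle\bar a\,(i\theta-L)^{-1}a\big\rangle_E .$$

*Proof.* The second limit holds because $i\theta-L$ is invertible.

For the first we use the usual corrector computation. Let $F$ solve
$$\big(\alpha^2(2+i\vartheta)-i\alpha\varphi-L\big)F=\alpha^2a .$$
Then $\|F\|\le\|a\|/2$ in $L^2(\Sigma_E)$. Write $F=c+F_\perp$ with $c=\langle F\rangle_E$. The spectral gap gives first $\|F_\perp\|\le C\alpha$, and then
$$F_\perp=i\alpha c\,(-L)^{-1}\varphi+O(\alpha^2).$$
Now average the equation over the shell. Since $\langle\varphi\rangle_E=0$ and $\langle\varphi(-L)^{-1}\varphi\rangle_E=d(E)$, we get
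$$c\,(2+i\vartheta+d(E))=\langle a\rangle_E+O(\alpha).$$
Finally, $\alpha^2\mathcal R=\langle\bar aF\rangle_E=c\,\langle\bar a\rangle_E+O(\alpha)$. ∎

### 4.3 Passage to a fixed time

*Proof of Proposition 3.* The maps $A\mapsto e^{itH_+}A$ and $A\mapsto Ae^{itH_-}$ are commuting, strongly continuous unitary groups for $\|\cdot\|_\tau$. Let $\mu$ be the joint spectral measure of the vector $a$. It is a positive measure on $\mathbb R^2$ of mass $\|a\|_2^2$, and
$$\int\bar a\,\mathcal Ta\,dp=\iint e^{it(x'-x)}\,d\mu,\qquad Q(z',z)=\iint\frac{d\mu(x',x)}{(x'-z')(x-z)} .$$
Convolve $\mu$ in both variables with the Poisson kernel of width $\eta$. This gives a nonnegative density of the same mass,
$$\mu_\eta(E',E)=\frac1{2\pi^2}\operatorname{Re}\big[Q(E'-i\eta,E+i\eta)-Q(E'+i\eta,E+i\eta)\big].$$
Since $\eta t=T$,
$$e^{-2T}\int\bar a\,\mathcal Ta\,dp=\iint e^{it(E'-E)}\mu_\eta(E',E)\,dE'\,dE.\tag{4.3}$$

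Split $\mu_\eta$ at $|E'-E|=\lambda^2\alpha$ and rescale the two parts:
$$\mu_1(\vartheta,E)=\eta\,\mu_\eta(E+\eta\vartheta,E)\,1_{\{|\vartheta|\le1/\alpha\}},\qquad\mu_2(\theta,E)=\lambda^2\mu_\eta(E+\lambda^2\theta,E)\,1_{\{|\theta|>\alpha\}} .$$
For regular $E$ and $\theta\ne0$, Proposition 7 and Lemma 8 show that these converge pointwise to
$$\nu_1=\frac\Phi\pi\,|\langle a\rangle_E|^2\frac{2+d}{(2+d)^2+\vartheta^2},\qquad\nu_2=\frac\Phi\pi\Big\langle\bar a\,\frac{-L}{\theta^2+L^2}\,a\Big\rangle_E .$$
Set $\nu_1=\nu_2=0$ at all other energies.

Because $\ker L$ consists of the constants, the spectral theorem gives
$$\int\nu_1\,d\vartheta=\Phi\,|\langle a\rangle_E|^2,\qquad\int\nu_2\,d\theta=\Phi\,\big(\langle|a|^2\rangle_E-|\langle a\rangle_E|^2\big).$$
By the co-area formula, $\nu_1$ and $\nu_2$ together have mass $\|a\|_2^2$. This is exactly the combined mass of $\mu_1$ and $\mu_2$. As in Scheffé's lemma, it follows that
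$$\sum_{i=1,2}\|\mu_i-\nu_i\|_1=2\sum_{i=1,2}\iint(\nu_i-\mu_i)_+\longrightarrow0,$$
by dominated convergence. In particular, critical energies, large energies and large energy differences need no separate estimate.

The right side of (4.3) therefore equals
$$\iint e^{iT\vartheta}\nu_1\,d\vartheta\,dE+\iint e^{iTN\theta}\nu_2\,d\theta\,dE+o(1).$$
The second integral tends to zero by the Riemann–Lebesgue lemma, since $TN\to\infty$. The first is
$$\int\Phi(E)\,|\langle a\rangle_E|^2e^{-(2+d(E))T}\,dE .$$
Cancelling $e^{-2T}$ proves Proposition 3, and with it Theorems 1 and 2. ∎
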